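\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}

\title{Beating Ratio Two with Two Servers in Every Metric Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the randomized \emph{$2$-server problem}, in which two servers move in a metric space to visit requests that arrive online, and the total distance traveled is to be minimized. The deterministic competitive ratio is exactly $2$. Randomization is known to do better on the line and in a few other special spaces, and it is a long-standing question whether it does better in general. We answer this question by giving a randomized algorithm that is $(2-\varepsilon)$-competitive in every metric space, for a very small absolute constant $\varepsilon>0$. The algorithm treats one server as divisible and rounds the resulting fractional solution without loss. The analysis refines the double coverage potential function.
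\end{abstract}

\section{Introduction}

The $k$-server problem of Manasse, McGeoch and Sleator~\cite{MMS} is a central model of online computation. An algorithm controls $k$ servers in a metric space and has to send one of them to each request, without knowing the later requests. It is compared with the cheapest schedule in hindsight. No deterministic algorithm has competitive ratio below $k$ on a space with more than $k$ points, and for $k=2$ this bound was matched in the same paper.

Randomization can help against an adversary that fixes the requests in advance. The dependence on $k$ has recently become much clearer. Bubeck, Coester and Rabani~\cite{BCR} proved that some spaces require ratio $\Omega(\log^2 k)$. Preprints from 2026 give a matching upper bound for all spaces~\cite{OAI} and prove the deterministic $k$-server conjecture~\cite{CKZ}. These statements do not decide the smallest case: is randomization of any use for two servers in a general metric space?

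\smallskip\noindent\textbf{Model and Motivation.}
We study two servers in an arbitrary metric space, against an oblivious adversary. In the language of facility reallocation~\cite{FKKLSZ}, there are two mobile facilities and one agent, who must be served at her own location at every stage. The best known lower bound on the randomized competitive ratio is $1+e^{-1/2}\approx1.6065$~\cite{CLLR}. To the best of our knowledge, the best upper bound for general spaces is still the deterministic bound of $2$. Improving it has been an open problem since the 1990s (see~\cite{BCL,BIKLO,BBL}).

\smallskip\noindent\textbf{Contribution.}
We give a single algorithm whose expected cost, in every metric space, is at most $2-\varepsilon$ times the optimum plus the initial distance between the servers. The constant $\varepsilon$ is explicit but extremely small. Our result thus shows that $2$ is not the right answer, while the optimal ratio remains open.

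Our approach shares two ingredients with the work of Fotakis et al.~\cite{FKKLSZ} on facility reallocation. The first is lossless rounding. A multistage fractional solution is written as an average of integral trajectories, each selected by comparing the cumulative mass with one fixed offset. They order the mass along the line. We order it by the time at which it leaves its current position, which makes sense in any metric space. The second ingredient is the double coverage potential, with which they pay for bringing the farther of two facilities towards the agents.

For two servers this potential gives an exact identity, which is linear in the fractional mass. It shows that ratio $2$ is preserved as long as the idle server is brought in at the right rate \emph{on average}. In Section~\ref{s:alg} we use this freedom to let a small part of the mass, the \emph{scout}, move much too eagerly, while the rest compensates. In Section~\ref{s:analysis} we show that the scout produces a strict saving whenever the optimum leaves one server unused for long. Varying the average rate, first slower and then faster, spreads this saving over all behaviors of the optimum.

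\smallskip\noindent\textbf{Related Work.}
Bartal, Chrobak and Larmore~\cite{BCL} obtained ratio $155/78$ on the line by splitting the servers into pieces. This is the closest predecessor of our result. Bang, Bein and Larmore~\cite{BBL} improved the ratio to $1.901$. Ratios below $2$ are also known for uniform spaces~\cite{MS}, for isosceles triangles~\cite{KMMO} and for cross polytope spaces~\cite{BIKLO}.

Several of our tools are classical. The potential function goes back to~\cite{CKPV,CDRS}. The unbiased rule that we perturb is the $2$-competitive memoryless algorithm of Coppersmith et al.~\cite{CDRS}, often called Random Slack. Moving at a rate that increases with time is the idea behind randomized ski rental~\cite{KMMO}. Lossless rounding of fractional servers on the line also appears in~\cite{Tur,DEHLS}, and~\cite{CC} discusses what is known about rounding for general $k$.

\section{Problem Definition and Preliminaries}\label{s:prelim}

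\begin{definition}[$2$-Server Problem]
Two servers start at points $x_0$ and $r_0$ of a metric space with distance $d$, and requests $r_1,\dots,r_T$ arrive one per stage. Before stage $t$, the \emph{active} server is at $r_{t-1}$ and the \emph{idle} server is at $x_{t-1}$. A solution has two options:
\begin{itemize}
\item It \emph{keeps}: the active server moves to $r_t$ at cost $\ell_t=d(r_{t-1},r_t)$, and $x_t=x_{t-1}$.
\item It \emph{swaps}: the idle server moves to $r_t$ at cost $d(x_{t-1},r_t)$, and $x_t=r_{t-1}$.
\end{itemize}
\end{definition}

By the triangle inequality, any other movement can be postponed at no extra cost. Hence some optimal offline solution has this form. We fix the requests and one such solution $\OPT$, and write $a_t$ for the position of its idle server, with $a_0=x_0$. The costs of $\OPT$ and of the online algorithm at stage $t$ are $\OPT_t$ and $\ALG_t$. Without the subscript, they denote the total costs.

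\begin{definition}\label{d:legs}
For a point $x$, let $e_t(x),f_t(x),m_t(x)$ be the unique numbers with
\[
d(x,r_{t-1})=e_t(x)+f_t(x),\qquad \ell_t=e_t(x)+m_t(x),\qquad d(x,r_t)=f_t(x)+m_t(x).
\]
They are nonnegative by the triangle inequality. If the idle server is at $x$ and the algorithm swaps with probability $p$, its \emph{bias} at stage $t$ is $p\cdot d(x,r_{t-1})-e_t(x)$.
\end{definition}

These three numbers are the legs of a tripod with ends $r_{t-1}$, $x$ and $r_t$. Random Slack is the algorithm whose bias is always $0$. We use the constants
\[
G=4\cdot10^7,\qquad R=800^{G},\qquad \beta=R^{-4},\qquad \eta=R^{-9}.
\]
They are chosen to make the estimates easy to check, since any numerical factor below can be absorbed into one power of $R$.

\section{A $(2-\varepsilon)$-Competitive Algorithm}\label{s:alg}

The algorithm works in phases, and each phase is built in two steps.
\begin{itemize}
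\item \textbf{Step 1:} Constructing a fractional solution whose total bias is prescribed at every stage.
\item \textbf{Step 2:} Rounding this solution with one random offset.
\end{itemize}
Both steps are carried out online. The result is Algorithm~\ref{alg}, whose guarantee is our main theorem.

\begin{theorem}\label{t:main}
In every metric space and for every request sequence, Algorithm~\ref{alg} satisfies
\[
\E[\ALG]\le\frac{2}{1+\eta}\,\OPT+d(x_0,r_0).
\]
\end{theorem}

\subsection{Formulating the Fractional Solution}

Consider a phase that starts with the idle server at $y$. When discussing one phase, we renumber the stages so that its first stage is $1$. If $y=r_0$, the phase is \emph{trivial}: it has one stage, in which the algorithm keeps. Assume now that $y\ne r_0$.

We write $e_t,f_t,m_t$ for $e_t(y),f_t(y),m_t(y)$, and set
\[
D_t=e_t+f_t,\qquad q_t=\frac{e_t}{D_t},\qquad S_1=1,\qquad S_{t+1}=(1-q_t)S_t.
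\]
Thus $S_t$ is the probability that Random Slack would not have used the server at $y$ before stage $t$. The \emph{weight} of stage $t$ is
\[
v_t=S_tq_tf_t=S_{t+1}e_t.
\]

\begin{definition}\label{d:phase}
The type of stage $t$ and its coefficient $c_t$ are as follows.
\[
\begin{array}{lll}
\text{slow:} & S_t>1/2\text{ and }S_{t+1}>1/400, & c_t=-14,\\
\text{closing:} & S_t>1/2\text{ and }S_{t+1}\le1/400, & c_t=70,\\
\text{fast:} & S_t\le1/2, & c_t=22000.
\end{array}
\]
The phase ends after the first stage $n$ at which one of the following holds.
\begin{enumerate}
\item[(E1)] Stage $n$ is closing, or $S_{n+1}\le1/800$.
\item[(E2)] $\sum_{t\le n}m_t\ge G\sum_{t\le n}e_t$.
\item[(E3)] There are no more requests.
\end{enumerate}
\end{definition}

The slow stages come before all other stages, and $S_t>1/800$ for all $t\le n$. Since $D_{t+1}\ge f_t=(1-q_t)D_t$, we have $D_t\ge S_tD_1>0$, so $q_t$ is well defined throughout the phase. Let
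\[
W=\sum_{t\le n}v_t,\qquad L=\sum_{t<n}\ell_t.
\]
The next lemma says that a phase takes place at a single distance scale. It is proved in Appendix~\ref{app:1}.

\begin{lemma}\label{l:scale}
If distances are scaled so that $D_1=1$, then $S_{t+1}\le f_t\le D_t\le R$ for all $t\le n$, and
\[
\sum_{t\le n}q_t\le8,\qquad \sum_{t\le n}e_t\le8R,\qquad W\le R,\qquad L\le RW\le R^2.
\]
\end{lemma}

We divide the idle server into two parts. A mass $\beta$ follows the random process below.

\begin{definition}[Scout]
The \emph{scout} starts with its idle server at $z_0=y$. At stage $t\le n$, with its idle server at $z_{t-1}$, it swaps with probability
\[
p_t=\min\Big\{1,\ \frac{e_t(z_{t-1})+R^3v_t}{d(z_{t-1},r_{t-1})}\Big\},
\]
where $p_t=1$ if the denominator is $0$. Its bias is $\min\{f_t(z_{t-1}),R^3v_t\}$, and $\sigma_t\in[0,R^3v_t]$ denotes the expectation of this bias.
\end{definition}

The distribution of $z_{t-1}$ is supported on $y$ and earlier requests. Hence $\sigma_t$ can be computed as soon as $r_t$ is known.

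The remaining mass $M_1=1-\beta$ waits at $y$. Of the mass $M_t$ that is still waiting at stage $t$, an amount $j_t$ swaps and leaves the phase, where
\begin{equation}\label{eq:mass}
j_t=M_tq_t+\frac{\eta c_tv_t-\beta\sigma_t}{D_t},\qquad M_{t+1}=M_t-j_t.
\end{equation}
This choice makes the total bias of the two parts equal to
\begin{equation}\label{eq:bias}
(j_tD_t-M_te_t)+\beta\sigma_t=\eta c_tv_t.
\end{equation}

\begin{lemma}\label{l:mass}
We have $S_t/2\le M_t\le2S_t$ for $t\le n+1$, and $S_tq_t/2\le j_t\le2S_tq_t$ for $t\le n$. In particular, $M_1\ge\dots\ge M_{n+1}\ge0$.
\end{lemma}

\begin{proof}
Write $\eta c_tv_t-\beta\sigma_t=\gamma_tv_t$ with $|\gamma_t|\le22000\eta+\beta R^3\le1/50$. Put $k_t=1-\beta-\sum_{i<t}\gamma_iq_i$. Since $v_t/D_t=S_tq_t(1-q_t)$, induction on~\eqref{eq:mass} gives
\[
M_t=k_tS_t,\qquad j_t=\big(k_t+\gamma_t(1-q_t)\big)S_tq_t.
\]
As $\sum_tq_t\le8$, both factors differ from $1$ by at most $\beta+9/50<1/2$.
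\end{proof}

\subsection{Rounding the Fractional Solution}

We lay out the unit of mass on $(0,1]$. The scout occupies $(M_1,1]$, and the mass that leaves at stage $t$ occupies $(M_{t+1},M_t]$. One offset $U$ then decides which part the real servers follow.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwData{Initial positions $x_0,r_0$ and requests that arrive one by one.}
\While{requests remain}{
Start a phase, with $y$ the current position of the idle server\;
\eIf{the phase is trivial}{keep for one stage\;}{
Draw $U$ uniformly from $(0,1]$\;
\For{each stage $t$ of the phase}{
Compute $M_{t+1}$ by~\eqref{eq:mass}\;
\uIf{$U>M_1$}{act as the scout, using fresh randomness\;}
\uElseIf{$U>M_{t+1}$}{swap and leave the phase\;}
\Else{keep\;}
}}}
\caption{Algorithm for two servers}\label{alg}
\end{algorithm}

Lemma~\ref{l:mass} gives the following.

\begin{observation}\label{o:round}
In a nontrivial phase, the algorithm acts as the scout with probability $\beta$. With probability $M_t$ it is still waiting at stage $t$, and given this it swaps with probability $j_t/M_t$. Thus the rounding reproduces the fractional solution exactly.
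\end{observation}

Note that $n$ and the numbers $S_t,v_t,\sigma_t,M_t$ depend only on $y$, the starting stage and the requests. The offset only decides whether the algorithm is the scout and whether it leaves before the phase ends.

\section{Bounding the Competitive Ratio}\label{s:analysis}

The analysis uses two nonnegative quantities that compare a point $x$ with the optimal solution:
\[
\lambda_t(x)=\frac{d(x,a_t)+d(x,r_t)-d(a_t,r_t)}2,\qquad
\chi_t(x)=\frac{d(x,a_{t-1})+d(a_{t-1},r_t)-d(x,r_t)}2.
\]
The first vanishes when $x$ lies between the two servers of $\OPT$. The second vanishes when a swap of $\OPT$ moves its server straight away from $x$. Expanding the definitions gives the next statement.

\begin{observation}\label{o:lambda}
We have $\lambda_t(x)\le d(x,r_t)$. Moreover,
\[
\begin{array}{lll}
\text{if $\OPT$ keeps at stage $t$:} & \lambda_t(x)=\lambda_{t-1}(x)+e_t(a_{t-1})-e_t(x), & \lambda_t(r_{t-1})=e_t(a_{t-1});\\[2pt]
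\text{if $\OPT$ swaps at stage $t$:} & \lambda_t(x)=f_t(x)=\lambda_{t-1}(x)+f_t(a_{t-1})-\chi_t(x), & \lambda_t(r_{t-1})=0.
\end{array}
\]
\end{observation}

The double coverage potential is $\Phi_t=2d(x_t,a_t)+d(x_t,r_t)$. We use a small perturbation of it, and define the \emph{surplus} $h_t$ of stage $t$:
\[
\Psi_t=\tfrac12\Phi_t-\tfrac{3\eta}2\,d(x_t,r_t)-\eta\lambda_t(x_t),\qquad
h_t=\OPT_t-\tfrac{1+\eta}2\,\ALG_t-\Psi_t+\Psi_{t-1}.
\]
Let $H$ be the expected total surplus of the stages that the algorithm spends in a phase, conditioned on its starting stage and on $y$. The main result of this section is the following.

\begin{lemma}\label{l:phase}
If a phase is trivial or satisfies (E1) or (E2), then $H\ge0$. Otherwise,
\[
H+\tfrac14M_{n+1}\,d(y,r_n)\ge0.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:main}]
In every execution, each stage is spent in exactly one phase. Whether a phase starts at a given stage and point depends only on earlier random choices. We may therefore sum Lemma~\ref{l:phase} over the finitely many possible phases, weighted by their probabilities.

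A nontrivial phase that satisfies only (E3) ends at the last request. With probability $M_{n+1}$ the algorithm waits throughout this phase, and then the final distance between its servers is $d(y,r_n)$. These events are disjoint for different phases. Hence, in the original numbering of the stages,
\[
\E\Big[\sum_{t=1}^Th_t+\tfrac14d(x_T,r_T)\Big]\ge0.
\]
The sum of the surpluses equals $\OPT-\frac{1+\eta}2\ALG-\Psi_T+\Psi_0$. Also, $\Psi_T\ge(\frac12-\frac{5\eta}2)d(x_T,r_T)\ge\frac14d(x_T,r_T)$, and $\Psi_0\le\frac12d(x_0,r_0)$ since $a_0=x_0$. It follows that
\[
\tfrac{1+\eta}2\,\E[\ALG]\le\OPT+\tfrac12d(x_0,r_0).\qedhere
\]
\end{proof}

It remains to prove Lemma~\ref{l:phase}. We first look at one stage and then at a whole phase.

\subsection{The Surplus of One Stage}

The next lemma shows that the bias is a bet on what $\OPT$ does. A positive bias gains if $\OPT$ swaps, and loses the same amount if $\OPT$ keeps. Its proof is in Appendix~\ref{app:2}.

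\begin{lemma}\label{l:stage}
Suppose that $x_{t-1}=x$ and that the algorithm swaps with probability $p$ and bias $b$. Let $w=(1-p)e_t(x)+pf_t(x)$. Then
\[
\E[h_t]\ge
\begin{cases}
-b+p\lambda_{t-1}(x)+\eta\big(m_t(x)-3w+p\,e_t(x)\big)&\text{if $\OPT$ keeps},\\[2pt]
\phantom{-}b+\chi_t(x)+\eta\big(m_t(x)-3w\big)&\text{if $\OPT$ swaps}.
\end{cases}
\]
\end{lemma}

In a trivial phase $b=w=0$, so $H\ge0$. From now on we fix a nontrivial phase and scale distances so that $D_1=1$. This changes none of the probabilities.

Let $\mathcal K$ and $\mathcal S$ be the sets of stages of the phase at which $\OPT$ keeps and swaps, respectively. We collect the nonnegative terms of Lemma~\ref{l:stage} that have no factor $\eta$ into the \emph{slack} of the waiting mass and of the scout:
\[
\rho=\sum_{t\in\mathcal K}j_t\lambda_{t-1}(y)+\sum_{t\in\mathcal S}M_t\chi_t(y),\qquad
\rho'=\E\sum_{t\in\mathcal K}p_t\lambda_{t-1}(z_{t-1}).
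\]

\begin{lemma}\label{l:sum}
Let $u_t=(c_t-13)v_t$ for $t\in\mathcal S$, and $u_t=j_te_t-(c_t+13)v_t$ for $t\in\mathcal K$. Then
\[
H\ge\rho+\beta\rho'+\eta\sum_{t\le n}\Big(u_t+\frac{m_t}{1600}\Big).
\]
\end{lemma}

\begin{proof}
By Observation~\ref{o:round}, we can apply Lemma~\ref{l:stage} to the waiting mass with factor $M_t$ and to the scout with factor $\beta$. The action of $\OPT$ is the same for both, so the two biases enter with the same sign. By~\eqref{eq:bias} they add up to $\eta c_tv_t$. Also $M_tm_t\ge m_t/1600$. We drop the nonnegative terms of the scout that are not part of $\rho'$. It remains to show that the terms $3w$ contribute at most $13W$ in total.

For the waiting mass, Lemma~\ref{l:mass} gives $M_tw=M_{t+1}e_t+j_tf_t\le4v_t$. This accounts for $12W$.

For the scout, let $e,f$ be the values of Definition~\ref{d:legs} at $z_{t-1}$. Since its bias lies in $[0,R^3v_t]$, we have $w\le2\frac{ef}{e+f}+R^3v_t$, where $0/0$ is read as $0$. Until the scout first swaps, $\frac{ef}{e+f}=v_t/S_t\le800v_t$. Afterwards $z_{t-1}$ is one of $r_0,\dots,r_{t-2}$. The fraction is then at most $e\le\ell_t$ for $t<n$, and at most $d(z_{n-1},r_{n-1})\le L$ for $t=n$. Since $L\le RW$, the scout contributes at most
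\[
3\beta\big((1600+R^3)W+4L\big)\le W.\qedhere
\]
\end{proof}

\subsection{The Surplus of One Phase}

We need two facts about the slack, both proved in Appendix~\ref{app:2}. The first concerns what follows a swap of $\OPT$. Unless it creates slack, $\OPT$ has to swap at almost all later stages by weight, and $f_t$ cannot fall much below its value at the swap.

\begin{lemma}\label{l:persist}
Suppose that $\mathcal S\ne\emptyset$, and let $s=\min\mathcal S$. Then
\begin{enumerate}
\item $\sum_{t\in\mathcal K,\,t>s}e_t\le R^3\rho$;
\item $f_{t'}\ge f_t-2R^3\rho$ whenever $t\in\mathcal S$ and $t<t'\le n$.
\end{enumerate}
\end{lemma}

The second fact is the reason for having a scout. If $\OPT$ only keeps until well into the fast stages, then the idle positions of the scout zigzag, and the zigzag appears as slack.

\begin{lemma}\label{l:scout}
Suppose that $\OPT$ keeps at stages $1,\dots,\tau$ of the phase, and that the fast stages among them have total weight more than $10^{-8}$. Then $\rho'\ge R^{-3}$.
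\end{lemma}

We also record three consequences of Definition~\ref{d:phase}.

\begin{observation}\label{o:types}
\mbox{}
\begin{enumerate}
\item Always $u_t\ge-22013\,v_t$. For $t\in\mathcal K$, we have $u_t\ge v_t$ if $t$ is slow, and $u_t\ge0$ if $t$ is closing.
\item If the phase has a fast stage, its slow stages have total weight at least $1/800$.
\item If (E1) holds, then $Q=\sum_{t\text{ not slow}}(c_t-13)S_tq_t$ lies in $[27,22000]$.
\end{enumerate}
\end{observation}

\begin{proof}
In the first claim, only the closing case needs an argument. There $1-q_t\le1/200$, so $e_t\ge199f_t$ and $j_te_t\ge\frac{199}2v_t\ge83v_t$.

For the other claims, note that $S_tq_t=S_t-S_{t+1}$. If there is a fast stage, these differences sum to at least $1/2$ over the slow stages. Each slow stage has $f_t\ge S_{t+1}>1/400$, which gives the second claim.

Under (E1), either there is a closing stage, with difference at least $\frac12-\frac1{400}$, or the differences of the fast stages sum to at least $\frac1{400}-\frac1{800}$. Both $57(\frac12-\frac1{400})$ and $21987/800$ exceed $27$. The upper bound on $Q$ holds because all differences sum to at most $1$.
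\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:phase}]
We use Lemma~\ref{l:sum} throughout, together with the bound $\sum_tu_t\ge-22013\,W$.

Suppose that (E2) holds. Since $e_t\ge v_t$, we get $\sum_tm_t/1600\ge GW/1600=25000\,W$, and so $H\ge0$.

Suppose that neither (E1) nor (E2) holds. Then $S_{n+1}>1/800$, so $M_{n+1}\ge1/1600$ and $d(y,r_n)\ge f_n\ge1/800$. The claim follows from $H\ge-22013\,\eta W\ge-22013\,R^{-8}$.

Finally, suppose that (E1) holds. Let $s=\min\mathcal S$, or $s=n+1$ if $\mathcal S$ is empty. Let $A$ be the total weight of the fast stages before $s$. If $A>10^{-8}$, Lemma~\ref{l:scout} gives
\[
H\ge\beta\rho'-22013\,\eta W\ge R^{-7}-22013\,R^{-8}\ge0.
\]
We may thus assume $A\le10^{-8}$, and we split the phase at $s$.

\smallskip\noindent\emph{Stages before $s$.}
These stages are all in $\mathcal K$. If none of them is fast, each has $u_t\ge0$. Otherwise they include all slow stages, and Observation~\ref{o:types} gives $\sum_{t<s}u_t\ge\frac1{800}-22013\,A$. In both cases $\sum_{t<s}u_t\ge0$. If $\mathcal S$ is empty, we are done.

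\smallskip\noindent\emph{Stages from $s$ on.}
A slow stage has $u_t\ge0$ if it is in $\mathcal K$, and $u_t=-27v_t$ if it is in $\mathcal S$. Any other stage has $u_t=(c_t-13)v_t$ if it is in $\mathcal S$, and $u_t\ge(c_t-13)v_t-44000\,e_t$ if it is in $\mathcal K$. By the first part of Lemma~\ref{l:persist},
\begin{equation}\label{eq:tail}
\sum_{t\ge s}u_t\ \ge\ -27\sum_{\substack{t\in\mathcal S\\ t\text{ slow}}}v_t+\sum_{\substack{t\ge s\\ t\text{ not slow}}}(c_t-13)v_t-44000R^3\rho.
\end{equation}
If $\mathcal S$ contains no slow stage, the right side is at least $-44000R^3\rho$.

Otherwise, let $\Lambda$ be the largest value of $f_t$ over the slow stages in $\mathcal S$. The first sum on the right of~\eqref{eq:tail} is at most $\Lambda\sum_tS_tq_t\le\Lambda$. Every stage that is not slow comes after the stage attaining $\Lambda$. By the second part of Lemma~\ref{l:persist}, the second sum is therefore at least
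\[
Q(\Lambda-2R^3\rho)\ge27\Lambda-44000R^3\rho.
\]
In both cases $\sum_{t\ge s}u_t\ge-88000R^3\rho$. We conclude that $H\ge(1-88000R^3\eta)\rho\ge0$.
\end{proof}

\begin{remark}
The slack of the scout pays for losses of the waiting mass, although only one of the two is realized in any execution. This is legitimate because the requests and $\OPT$ do not depend on $U$. Some use of this independence is unavoidable, since the lower bound of $2$ also holds for randomized algorithms against adaptive online adversaries~\cite{RS}.
\end{remark}

\section{Open Problems}

The main question left is the value of the optimal randomized ratio for two servers, which is at least $1+e^{-1/2}$ and strictly below $2$. A first goal is a general bound close to the $1.901$ known for the line. Our constant is so small mainly because distances may grow by the factor $R$ within a phase, and we expect that a finer choice of phases avoids this. We also do not know whether some metric space is strictly harder than the line, or whether a ratio below $2$ can be achieved in general while storing only a bounded number of points. Finally, one can ask whether randomization beats the deterministic ratio $k$ in all spaces for each fixed $k\ge3$.

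\appendix
\section{Appendix}

\subsection{Omitted proofs of Section~\ref{s:alg}}\label{app:1}

\begin{proof}[Proof of Lemma~\ref{l:scale}]
We have seen that $D_t\ge S_t$, so $f_t=(1-q_t)D_t\ge S_{t+1}$.

Put $Y_t=1+G\sum_{i<t}e_i$. We have $D_{i+1}\le D_i+m_i$, and (E2) fails at every stage before $n$. Hence $D_t\le1+\sum_{i<t}m_i\le Y_t$ for all $t\le n$. It follows that $Y_{t+1}=Y_t+Gq_tD_t\le(1+Gq_t)Y_t$. Since
\[
\sum_{i<n}q_i\le\ln(1/S_n)\le\ln800<7,
\]
we obtain $D_t\le Y_t\le800^G=R$ for $t\le n$, and $\sum_{t\le n}q_t\le8$. Consequently $\sum_te_t=\sum_tq_tD_t\le8R$ and $W\le R\sum_tS_tq_t\le R$.

Finally, $e_t=v_t/S_{t+1}\le800v_t$ for $t<n$. Using once more that (E2) fails before stage $n$,
\[
L=\sum_{t<n}(e_t+m_t)\le(G+1)\sum_{t<n}e_t\le800(G+1)W\le RW.\qedhere
\]
\end{proof}

\subsection{Omitted proofs of Section~\ref{s:analysis}}\label{app:2}

\begin{proof}[Proof of Lemma~\ref{l:stage}]
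Write $e,f,m,\chi$ for the values at $x$ and stage $t$, and let $D=e+f$, $a=a_{t-1}$ and $\lambda=\lambda_{t-1}(x)$.

If the algorithm keeps, it pays $e+m$ and its servers end at distance $f+m$. If it swaps, it pays $f+m$ and they end at distance $e+m$. Hence $\E[\ALG_t]=m+w$, and the expected change in the distance between its servers is $m-w$. Substituting into the definition of $h_t$ gives
\begin{equation}\label{eq:h}
\E[h_t]=g+\eta\big(m-2w+\E[\lambda_t(x_t)]-\lambda\big),\qquad\text{where }\ g=\OPT_t-m-\E[d(x_t,a_t)]+d(x,a).
\end{equation}

Suppose that $\OPT$ keeps. Then $\OPT_t=e+m$ and $a_t=a$. As $d(r_{t-1},a)-d(x,a)=D-2\lambda$, we get
\[
g=e-p(D-2\lambda)=-b+2p\lambda.
\]
By Observation~\ref{o:lambda}, $\lambda_t(x)\ge\lambda-e$ and $\lambda_t(r_{t-1})=e+\lambda_t(x)-\lambda\ge e-\lambda$. Therefore
\[
\E[\lambda_t(x_t)]-\lambda\ge-(1-p)e+p(e-2\lambda)\ge-w+pe-2p\lambda.
\]
Since $2-2\eta\ge1$, the first bound follows from~\eqref{eq:h}.

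Suppose that $\OPT$ swaps. Then $\OPT_t+d(x,a)=2\chi+f+m$ and $\E[d(x_t,a_t)]=(1-p)D$. Thus
\[
g=2\chi+f-(1-p)D=b+2\chi.
\]
By Observation~\ref{o:lambda}, $\E[\lambda_t(x_t)]=(1-p)f$ and $\lambda\le f+\chi$. So $\E[\lambda_t(x_t)]-\lambda\ge-w-\chi$, and the second bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:persist}]
Let $F=\sum_{t\in\mathcal K,\,t>s}e_t$. Call a stage $t\in\mathcal K$ with $t>s$ \emph{early} if $\sum_{i\in\mathcal K,\,s<i<t}e_i\le1/1600$. Since $F\le8R$, the values $e_t$ of the early stages sum to at least
\[
\min\Big\{F,\frac1{1600}\Big\}\ge\frac{F}{12800R}.
\]
Consider an early stage $t$, and let $s'$ be the last stage of $\mathcal S$ before it. As $s'<n$, we have $\lambda_{s'}(y)=f_{s'}\ge S_{s'+1}>1/800$. By Observation~\ref{o:lambda}, each stage $i$ strictly between $s'$ and $t$ lowers $\lambda(y)$ by at most $e_i$. Hence $\lambda_{t-1}(y)\ge1/1600$. Moreover, $j_t\ge S_tq_t/2\ge e_t/(1600R)$. Summing over the early stages,
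\[
\rho\ge\frac1{1600^2R}\cdot\frac F{12800R}\ge\frac F{R^3}.
\]
This is the first claim.

For the second claim, we have $\lambda_t(y)=f_t$ because $t\in\mathcal S$. Put $\delta_i=e_i$ for $i\in\mathcal K$ and $\delta_i=\chi_i(y)$ for $i\in\mathcal S$. By Observation~\ref{o:lambda}, both $\lambda_i(y)$ and $f_i$ are at least $\lambda_{i-1}(y)-\delta_i$. (For $f_i$ with $i\in\mathcal K$, use $f_i=D_i-e_i$ and $D_i\ge\lambda_{i-1}(y)$.) Since $M_i\ge1/1600$ for $i\le n$,
\[
f_{t'}\ge f_t-\sum_{t<i\le t'}\delta_i\ge f_t-F-1600\rho\ge f_t-2R^3\rho.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:scout}]
Let $J$ be the random set of stages $t\le\tau$ at which the scout swaps. Let $P=\sum_{t\in J}d(z_{t-1},r_{t-1})$ be the length of the polygon through its successive idle positions. This polygon starts at $y$ and visits a subsequence of $r_0,\dots,r_{n-1}$, so $P\le1+L\le1+R^2$.

\smallskip\noindent\emph{Eliminating $\OPT$.}
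Define
\[
\theta_t(x)=\frac{d(x,y)+d(x,r_t)-d(y,r_t)}2\ge0,
\]
which is $\lambda_t(x)$ with $y$ in place of $a_t$. Up to stage $\tau$, the idle server of $\OPT$ stays at one point $a$. Since $z_t=r_{t-1}$ for $t\in J$, both sums below telescope:
\[
2\sum_{t\in J}\lambda_{t-1}(z_{t-1})=P+d(y,a)-d(z_\tau,a)\ge P-d(y,z_\tau)=2\sum_{t\in J}\theta_{t-1}(z_{t-1}).
\]
Given the past, $t\in J$ has probability $p_t$. Hence
\begin{equation}\label{eq:theta}
\rho'\ge\E\sum_{t\in J}\theta_{t-1}(z_{t-1})=\E\sum_{t\le\tau}p_t\,\theta_{t-1}(z_{t-1}).
\end{equation}

\smallskip\noindent\emph{The scout swaps at almost all stages, by weight.}
If $t\le\tau$ and $t\notin J$, then $p_t<1$, so $p_t\,d(z_{t-1},r_{t-1})\ge R^3v_t$. Therefore
\[
\E\sum_{t\le\tau,\ t\notin J}v_t\le\frac{\E[P]}{R^3}\le\frac{1+R^2}{R^3}\le\frac{10^{-8}}2.
\]
Let $\mathcal E$ be the event that the sum on the left is at most $10^{-8}$. By Markov's inequality, $\mathcal E$ has probability at least $1/2$. On this event $J$ contains a fast stage. Let $J_0$ be the set of slow stages in $J$. On $\mathcal E$, Observation~\ref{o:types} also gives
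\begin{equation}\label{eq:J0}
\sum_{t\in J_0}e_t\ge\sum_{t\in J_0}v_t\ge\frac1{800}-10^{-8}\ge\frac1{1600}.
\end{equation}

\smallskip\noindent\emph{Each swap at a slow stage creates slack.}
Assume that $\mathcal E$ holds, and take $t\in J_0$ with $e_t>0$. Let $t'$ be the next element of $J$, which exists because $J$ contains a fast stage. Before each of the stages $t+1,\dots,t'$, the idle server of the scout is at $z=r_{t-1}$. Put
\[
L_t=\ell_t+\dots+\ell_{t'-1},\qquad X_t=\theta_{t'-1}(z)+\sum_{t<i\le t'}p_i\,\theta_{i-1}(z).
\]
We claim that $X_t\ge e_t^2/(4L_t)$.

As in Observation~\ref{o:lambda}, we have $\theta_t(z)=e_t$ and $\theta_i(z)\ge\theta_{i-1}(z)-e_i(z)$. Also $e_t\le L_t$. For $t<i\le t'$ we have $d(z,r_{i-1})\le L_t$, and hence $p_i\ge e_i(z)/L_t$.

If $\theta_{t'-1}(z)\ge e_t/2$, the first term of $X_t$ proves the claim. Otherwise, let $i^*\le t'-1$ be the first stage after $t$ with $\theta_{i^*}(z)<e_t/2$. Then $\sum_{t<i\le i^*}e_i(z)\ge e_t/2$, while $\theta_{i-1}(z)\ge e_t/2$ for all these $i$. So the sum in $X_t$ is at least $e_t^2/(4L_t)$, and the claim holds again.

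\smallskip\noindent\emph{Summing up.}
The ranges of stages that define the different $L_t$ are disjoint, so $\sum_tL_t\le L\le R^2$. On $\mathcal E$, the Cauchy--Schwarz inequality and~\eqref{eq:J0} give
\[
\sum_tX_t\ge\frac{\big(\sum_{t\in J_0}e_t\big)^2}{4\sum_tL_t}\ge\frac1{4\cdot1600^2R^2}.
\]
On the other hand, $\sum_tX_t$ is at most the total of the two nonnegative random sums in~\eqref{eq:theta}, whose expectation is at most $2\rho'$. Since $\mathcal E$ has probability at least $1/2$,
\[
\rho'\ge\frac1{16\cdot1600^2R^2}\ge R^{-3}.\qedhere
\]
\end{proof}

\end{document}
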